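\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\ii}{\mathrm i}

\title{Confinement by KAM tori, uniformly in the masses, of $N$ gravitating bodies at comparable distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Arnold asked whether bounded motions of the $N$-body problem have positive measure for arbitrary masses and comparable distances. We show that for each $N$ there is a constant $K$ such that, for all positive masses, the quasi-periodic motions in space whose mutual distances remain between $1$ and $K$ have positive measure. We also show that the threshold in Arnold's planetary theorem is independent of the ratios of the planetary masses. The obstacle is that the symplectic form loses rank when a mass vanishes or an orbit shrinks to a point. A blow-up extends the vector field to these limits, and Kolmogorov's iteration, carried out on vector fields, is unaffected by the loss of rank.
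\end{abstract}

\section*{Introduction}

The positions $p_0,\dots,p_n\in\R^3$ of $N=n+1\ge3$ gravitating bodies with masses $m_j>0$ obey
\begin{equation}\label{newton}
\ddot p_j=\sum_{k\ne j}m_k\frac{p_k-p_j}{|p_k-p_j|^3}.
\end{equation}
With the center of mass at rest at the origin, the phase space is an open subset of $\R^{6n}$, and measure will mean Lebesgue measure there. The equations are invariant under rotations, and lengths or masses can be rescaled at the cost of rescaling time. So we may assume that the largest mass is $m_0=1$. Body $0$ will be called the star and the others planets, however heavy they are. Put
\[
\mu=\max_{j\ge1}m_j\in(0,1],\qquad r_j=m_j/\mu\in(0,1].
\]

For $\mu=0$ the planets move on Kepler ellipses. The planetary theorem of Arnold [1963] states that, once the radii and the ratios $r_j$ are fixed, quasi-periodic motions near the circular coplanar ones have positive measure when $\mu$ is below a threshold. It was proved for two planets in space by Robutel [1995], and in general by Herman and F\'ejoz (F\'ejoz [2004]) and by Chierchia and Pinzari [2011]. Pinzari [2018] extended it to larger eccentricities and inclinations. In these results the threshold depends on the ratios. For three bodies the masses need not be small, provided that one body is far from the other two: see Jefferys and Moser [1966], Lieberman [1971], F\'ejoz [2002] and Zhao [2014].

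Problem 1963-3 of Arnold [2004] asks, in its first part, whether bounded motions of three, or more, bodies fill a set of positive measure \emph{for any values of the masses and for distances comparable with each other}. Comparability is not quantified there. We take it to mean that the ratios of the distances are bounded by a constant depending on $N$ alone. To our knowledge the question has remained open. For $N\ge4$ the results just cited concern small masses only. Moreover, results for individual masses cannot simply be patched together, because the set of masses is not compact. As a ratio $r_j$ tends to zero the symplectic form drops rank, and the constants in the usual KAM theorems deteriorate.

This article answers the question affirmatively for every $N$, and removes the dependence of the planetary threshold on the ratios. The precise statements are Theorems~\ref{main} and~\ref{planet} of the Summary.

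The approach comes from Patrick [2002], who studied an underwater vehicle at a momentum where the symplectic leaves change dimension. He blew up the degenerate set, so that the vector field extends to a boundary on which it has an additional symmetry. He then treated the departure from the boundary as a symmetry-breaking perturbation, by KAM theory. We do the same at vanishing masses and vanishing semi-major axes. Here, however, the symplectic form stays degenerate on the boundary, so that the estimates have to be made on vector fields and not on Hamiltonians. Running the iteration within a Lie algebra of vector fields goes back to Moser [1967]. The nearest relatives of Propositions~\ref{kol} and~\ref{scales} below are the theorem of Dolgopyat, Fayad and Paradela [2026] on infinitely many weakly coupled particles with decaying masses, and the multi-scale theorem of Han, Li and Yi [2010].

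\section{The blow-up construction}

\subsection{Masses and axes}\label{blow}

Let $M_j=m_0+\dots+m_j$ and $\sigma_j=m_j/M_j$. Let $q_j$ be the Jacobi vector from the center of mass of the bodies $0,\dots,j-1$ to $p_j$. We use the velocities $v_j=\dot q_j$ in place of momenta. After division by $\mu$, the symplectic form is $\sum w_j\,dq_j\wedge dv_j$, with $w_j=r_jM_{j-1}/M_j$, and the Hamiltonian is
\[
H=\sum_jw_j\Bigl(\frac{|v_j|^2}2-\frac{M_j}{|q_j|}\Bigr)+\mu\sum_{j<k}w_jr_kV(\rho_{jk},q_j,\sigma_j),
\]
where $\rho_{jk}=q_k+\sum_{j<i<k}\sigma_iq_i$ and
\[
V(\rho,q,\sigma)=\frac1{\sigma(1-\sigma)}\Bigl(\frac1{|\rho|}-\frac{1-\sigma}{|\rho+\sigma q|}-\frac\sigma{|\rho-(1-\sigma)q|}\Bigr).
\]
To see this, note that $\rho_{jk}$ is the position of body $k$ relative to the center of mass of the bodies $0,\dots,j$. In the potential felt by body $k$, merge these bodies at their center of mass for $j=1,\dots,k-1$ in turn, and add the differences. The function $V$ is analytic for $|q|<|\rho|$ and $0\le\sigma\le1$, and
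\begin{gather}
V(\rho,q,0)=\frac1{|\rho|}+\frac{\rho\cdot q}{|\rho|^3}-\frac1{|\rho-q|},\label{V0}\\
V=V_2(\rho,q)+O(|q|^3),\qquad V_2(\rho,q)=\frac{|\rho|^2|q|^2-3(\rho\cdot q)^2}{2|\rho|^5}.\notag
\end{gather}
The term $w_jr_kV(\rho_{jk},q_j,\sigma_j)$ gives to the planets $j$, $k$, and $i$ with $j<i<k$, the respective accelerations
\begin{equation}\label{acc}
-r_k\nabla_qV,\qquad-w_j\frac{M_k}{M_{k-1}}\nabla_\rho V,\qquad-w_jr_k\frac\mu{M_{i-1}}\nabla_\rho V.
\end{equation}
Hence the vector field extends analytically to the closed cube $(\mu,r)\in[0,1]^{n+1}$.

The axes are blown up by
\[
q_j=M_j^{1/3}\ep_j^2x_j,\qquad v_j=M_j^{1/3}\ep_j^{-1}y_j.
\]
The symplectic form becomes $\sum\eta_j\,dx_j\wedge dy_j$, with \emph{weights} $\eta_j=w_jM_j^{2/3}\ep_j$, and the angular momentum is $\sum\eta_j\,x_j\times y_j$. Let $(\ell,L,g,G,h,Z)$ be the Delaunay variables of $(x,y)$ for the Kepler problem with unit constants. Thus $L^2$ is the semi-major axis, $G=L\sqrt{1-e^2}$ and $Z=G\cos i$. Then
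\begin{equation}\label{ham}
H=-\sum_j\frac{\eta_j\ep_j^{-3}}{2L_j^2}+\mu\sum_{j<n}\eta_j\ep_j^3U_j,\qquad
U_j=M_j^{-2/3}\ep_j^{-4}\sum_{k>j}r_kV(\rho_{jk},q_j,\sigma_j).
\end{equation}
The field of the $j$th Kepler term is $\ep_j^{-3}L_j^{-3}\partial_{\ell_j}$. The function $U_j$ involves only the planets $j,\dots,n$, and
\[
U_j=Q_j+O(\ep_j^2),\qquad Q_j=\sum_{k>j}r_kV_2(\rho_{jk},x_j).
\]
By \eqref{acc} the following holds, for fixed $\ep_{j+1},\dots,\ep_n$.
\begin{quote}
(B) The field of $\eta_jU_j$ is analytic in the phase variables, in $(\mu,r)\in[0,1]^{n+1}$, and in $\ep_j$ near $0$. At $\ep_j=0$ it moves only planet $j$, and does so according to the Hamiltonian $Q_j$ and the form $dx_j\wedge dy_j$.
\end{quote}

\subsection{Elimination of the nodes}

Let $\Sigma$ be the set of states whose angular momentum is a positive multiple of the vertical vector $e_3$. It is defined in the same way for any group of planets, and for a single planet it consists of the prograde horizontal motions. The field of a rotation invariant Hamiltonian is tangent to $\Sigma$. The next proposition is a form of the reduction of Jacobi and of Deprit [1983]. Like that of Chierchia and Pinzari [2011], it is regular at zero inclination.

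\begin{proposition}\label{nodes}
There are analytic maps $R_1,R_2$ into $SO(3)$, defined near the half-line $\{s\in\R^3:s_1=s_2=0,\ s_3\ge0\}$ and equal to the identity on it, with the following property. Divide the planets into two groups. Let $z$ be a state of the first with angular momentum $Ge_3$, $G>0$, and let $u$ be a state of the second with angular momentum $S$. Then
\[
\Psi(z,u)=\bigl(R_1(S/G)z,\ R_2(S/G)u\bigr)
\]
has angular momentum $(G+S_3)e_3$, and $\Psi$ pulls the symplectic form back to the sum of the forms of the two groups. The map $\Psi$ commutes with rotations about $e_3$, with reflection in the horizontal plane, and with the Kepler flow of each planet.
\end{proposition}

\begin{proof}
Put $b=|e_3\times s|$, and let $R_k$ be the rotation with rotation vector $t_k\,e_3\times s$. The requirement $R_1e_3+R_2s=(1+s_3)e_3$ reads
\[
e^{\ii t_1b}+e^{\ii t_2b}(s_3+\ii b)=1+s_3.
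\]
Divide the imaginary part by $b$ and the real part by $b^2$. The resulting equations are analytic in $(t_1,t_2,b^2,s_3)$, and at $b=0$ they are
\[
t_1+s_3t_2+1=0,\qquad-\tfrac12t_1^2-\tfrac12s_3t_2^2-t_2=0.
\]
With $\beta=\sqrt{1+s_3}$, a solution is $t_1=-1/\beta$, $t_2=-1/(\beta^2+\beta)$, and the Jacobian there is $-\beta$. The implicit function theorem gives $t_1,t_2$ as analytic functions of $(b^2,s_3)$. The commutation properties follow from the form of $R_k$.

A variable rotation $R$ of a group with angular momentum $C$ adds $\varpi\cdot RC$ to the Liouville form, where $\varpi$ is the vector of $dR\,R^{-1}$. Where $b\ne0$, both $R_k$ are rotations, through angles $\alpha_k$, about the same horizontal unit vector $\mathbf n$. If $\chi$ is the longitude of $\mathbf n$, then $\varpi_k=(e_3-R_ke_3)\,d\chi+\mathbf n\,d\alpha_k$. Since $\mathbf n$ is orthogonal to both angular momenta, the total addition is
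\[
\bigl(e_3\cdot(GR_1e_3+R_2S)-G-S_3\bigr)\,d\chi=0.
\]
The case $b=0$ follows by continuity.
\end{proof}

In particular, a rotation invariant function of one group alone has the same expression, and the same Hamiltonian field, before and after $\Psi$.

\subsection{The dynamics on the boundary}

Suppose that $\rho$ runs over a horizontal Kepler ellipse with $L=1$ and angular momentum $c$. Integration in the true anomaly gives the time average
\begin{equation}\label{ring}
\langle V_2(\rho,x)\rangle=\frac{3x_3^2-|x|^2}{4c^3}.
\end{equation}
So the averaged system at $\ep_j=0$ has an axial symmetry which the original system lacks. Averaging $3x_3^2-|x|^2$ in turn over the ellipse of $x$, at $L=1$, gives the integrable Hamiltonian of Lidov [1962] and Kozai [1962],
\[
F=3G^2-\tfrac32Z^2-\tfrac52+\tfrac{15}2(1-G^2)(1-Z^2/G^2)\sin^2g.
\]
Expand $F$ to second order in $\Gamma=1-G$ and $\Theta=G-Z$, and average over $g$, which appears only in the term $30\,\Gamma\Theta\sin^2g$. The result is
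\[
\bar F=-1-3\Gamma+3\Theta+\tfrac32\Gamma^2+12\,\Gamma\Theta-\tfrac32\Theta^2.
\]
At $\Gamma=\Theta=0$, $c=1$, the Hessians of $\bar F$ and of $c^{-3}\bar F$ have the determinants
\begin{equation}\label{dets}
\begin{vmatrix}3&12\\12&-3\end{vmatrix}=-153,\qquad
\begin{vmatrix}3&12&9\\12&-3&-9\\9&-9&-12\end{vmatrix}=-108.
\end{equation}

\begin{proposition}\label{kozai}
The system $F$ has invariant tori with arbitrarily small positive eccentricity and inclination, about which there are analytic action-angle variables. In these variables the Hessian of $F$ is invertible. So is that of $c^{-3}F$, where $c$ is an additional action close to $1$.
\end{proposition}

\begin{proof}
Put $Z=1-u$ and $\Theta=ut$. Then $(F+1+3u)/u$ is analytic in $(g,t,u)$ near $t=\frac12$, $u=0$, and equals $6t$ at $u=0$. For small $u>0$ its level curves are therefore graphs over $g$. Let $\bar\Theta$ be the mean of $\Theta$ over such a graph. Then $\bar\Theta$ and $Z$ are actions, and the implicit function theorem gives
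\[
F=\bar F(u-\bar\Theta,\bar\Theta)+u^3f(\bar\Theta/u,u)
\]
with $f$ analytic. At $\bar\Theta=u/2$, the last term and its derivatives of order at most two tend to zero with $u$. Now use \eqref{dets}.
\end{proof}

\section{Normal forms with degenerating weights}

\subsection{Uniform tori}

A family of real analytic maps or vector fields, given near a compact set, is \emph{uniform} if its members extend holomorphically to a complex neighborhood of fixed size and have a common bound there. Our families are indexed by the masses.

On $\T^d\times\R^d$ we use the forms $\sum\eta_i\,d\theta_i\wedge dI_i$. The weights $\eta_i$ are positive and depend on the index, and \emph{no upper or lower bound on them is assumed}. A field is Hamiltonian if it equals
\[
\sum\eta_i^{-1}\bigl(H_{I_i}\partial_{\theta_i}-H_{\theta_i}\partial_{I_i}\bigr)
\]
for a function $H$ periodic in $\theta$. Averaging over angles, and any other Fourier multiplier applied to the components, takes Hamiltonian fields to Hamiltonian fields. The same is true of brackets, and of pull-back by symplectic maps. These operations never refer to the values of the weights.

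A Hamiltonian field is in \emph{Kolmogorov form} if it is
\[
(\omega+O(I))\cdot\partial_\theta+O(|I|^2)\cdot\partial_I,\qquad|k\cdot\omega|\ge\gamma|k|^{-d}\quad(0\ne k\in\mathbb Z^d),
\]
where $\gamma>0$, and if its \emph{twist} $T$ is invertible. The twist is the $\theta$-average, at $I=0$, of the derivative of $\dot\theta$ with respect to $I$.

A \emph{uniform chart} is a uniform family of immersions $\psi$ of a neighborhood of $\T^d\times\{0\}$, with $D\psi$ uniformly injective, which pull the symplectic form back to a weighted form. A uniform field $X$ tangent to the image pulls back to the uniform field $(D\psi^tD\psi)^{-1}D\psi^t\,X\circ\psi$. A family of fields has \emph{uniform tori} if, in some uniform chart of full dimension, it is uniform and in Kolmogorov form, with $\gamma^{-1}$ and $T^{-1}$ bounded.

Two standard facts will be used.
\begin{quote}
(D) Every ball of radius $\alpha\le1$ in $\R^d$ contains a vector $\omega$ which satisfies the Diophantine condition with $\gamma=c_d\alpha$, where $c_d>0$ depends only on $d$.
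\end{quote}
This follows by adding the volumes of the excluded slabs. Consequently a uniform integrable field $\nu(I)\cdot\partial_\theta$, with $D\nu$ uniformly invertible, has uniform tori.
\begin{quote}
(P) If one analytic Hamiltonian field is in Kolmogorov form, then every neighborhood of $I=0$ contains a set of positive measure filled by invariant tori with quasi-periodic flow.
\end{quote}
For this see P\"oschel [1982] and Eliasson, Fayad and Krikorian [2015]. It will only be applied to fixed masses, for which the weights can be absorbed into the actions.

A subset of $\Sigma$ of positive measure sweeps out, under rotations, a subset of the phase space of positive measure. Thus it is enough to find one torus in Kolmogorov form in $\Sigma$. In doing so we may use Herman's device (F\'ejoz [2004]) of adding to $H$ a function of the vertical angular momentum. This composes each motion in $\Sigma$ with a steady rotation about $e_3$, which affects neither the distances nor quasi-periodicity.

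\subsection{Kolmogorov's normal form}

Let $\|\cdot\|_s$ be the supremum of the components on the complex domain $D_s=\{|\operatorname{Im}\theta|<s,\ |I|<s\}$. The following is the theorem of Kolmogorov [1954], with constants that depend neither on the weights nor on the size of $\omega$.

\begin{proposition}\label{kol}
There is an exponent $\beta$, depending only on $d$, with the following property. Let $B\ge2$ and $1/B\le s\le1$. Let $A$ be in Kolmogorov form, with
\[
\|A-\omega\cdot\partial_\theta\|_s\le B,\qquad|T^{-1}|\le B,\qquad\gamma^{-1}\le B.
\]
If $P$ is Hamiltonian and $\|P\|_s=\delta\le B^{-\beta}$, then there is a symplectic map $\Phi:D_{s/2}\to D_s$, with $\|\Phi-\mathrm{id}\|_{s/2}\le\delta^{1/2}$, such that $\Phi^*(A+P)$ is in Kolmogorov form with the same $\omega$. It satisfies the same bounds on $D_{s/2}$ with $2B$ in place of $B$.
\end{proposition}

\begin{proof}
Write $[W,X]=DX\,W-DW\,X$, and let $\cD=\omega\cdot\partial_\theta$ act on components, so that $[W,\omega\cdot\partial_\theta]=-\cD W$. Let $X^{(k)}$ be the field of the part of the Hamiltonian of $X$ which has degree $k$ in $I$. It consists of the terms of degree $k-1$ in the $\theta$-components of $X$ and of degree $k$ in the $I$-components. Cauchy's inequality therefore bounds it without reference to the weights.

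The $I$-components of a Hamiltonian field are $\theta$-derivatives, and so have zero mean. Thus $W_0=\cD^{-1}P^{(0)}$ is defined. For $\xi\in\R^d$ the field
\[
R=P^{(1)}+[W_0+\xi\cdot\partial_I,\,A^{(2)}]
\]
is Hamiltonian of degree one. Its mean is $(v+T\xi)\cdot\partial_\theta$, with $v$ independent of $\xi$. Take $\xi=-T^{-1}v$, and put
\[
W=W_0+\xi\cdot\partial_I+\cD^{-1}R,\qquad A_+=A+P+[W,A].
\]
Then $A_+$ is Hamiltonian, $A_+^{(0)}=0$, and $A_+^{(1)}=\omega\cdot\partial_\theta$. The flow $\Phi^t$ of $W$ is symplectic, and $(\Phi^1)^*(A+P)=A_++P_+$, where
\[
P_+=\int_0^1(\Phi^t)^*\bigl[W,\,P+(1-t)[W,A]\bigr]\,dt
\]
is again Hamiltonian.

Let $0<\sigma<s/4$. The usual Cauchy and Fourier estimates bound $W$, $\cD W$, $[W,A]$, $A_+-A$ and the change in the twist by $(B/\sigma)^q\delta$ on $D_{s-\sigma}$, with $q$ depending only on $d$. Here $\cD W=P^{(0)}+R$, so that no bound on $\omega$ is needed. After enlarging $q$,
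\[
\|P_+\|_{s-2\sigma}\le(B/\sigma)^q\delta^2\quad\text{provided that}\quad(B/\sigma)^q\delta\le1.
\]
Iterate with $\sigma_k=2^{-k-3}s$, using $2B$ as the bound at each stage. The errors satisfy $\delta_{k+1}\le(2^{k+4}B^2)^q\delta_k^2$. For large $\beta$ they decrease superexponentially, and $\sum(2^{k+4}B^2)^q\delta_k\le B^{q'}\delta$ with $q'=q'(d)$. Hence the bound $2B$ is maintained, and the compositions converge on $D_{s/2}$ to the required map.
\end{proof}

\subsection{Several time scales}

Consider a product of three phase spaces, of which the second may be absent, and on it the fields
\begin{equation}\label{three}
X_\ep=X_1+\ep^3X_2+\ep^6Y_\ep.
\end{equation}
Here $X_1$ and $X_2$ are Hamiltonian fields on the first and second factors. They are independent of $\ep$ and have uniform tori $\cT_1$ and $\cT_2$. The field $Y_\ep$ is uniform jointly in the phase variables and in $\ep$ near $0$. For $\ep>0$ it is Hamiltonian for the product form, in which each factor may be multiplied by a positive function of $\ep$. Let $\bar Y$ be the third component of $Y_0$, averaged over the angles of $\cT_1\times\cT_2$.

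\begin{proposition}\label{scales}
Suppose that $\bar Y$ has uniform tori $\cT_3$. Then there is $\ep_*>0$, independent of the index, such that for each fixed $\ep\in(0,\ep_*)$ the family $X_\ep$ has uniform tori. Their distance from $\cT_1\times\cT_2\times\cT_3$ tends to zero with $\ep$, uniformly in the index.
\end{proposition}

The proof occupies the rest of this section. Work in the charts of the three tori, with variables $(\theta^a,I^a)$, frequencies $\omega_a$ and twists $T_a$, $a=1,2,3$. Let $d$ be the total number of angles, and fix an integer $M>8\beta$. A field is called \emph{negligible} if it is Hamiltonian and uniform, and its components are $O((|I|+|\ep|)^M)$. All changes of variables below are uniform and symplectic, and preserve the set $I=0$, $\ep=0$. They therefore preserve negligible fields, which will be set aside as they arise.

\paragraph{Averaging.}
Give $\ep$ and each action a positive degree. Give $\partial_I$ the negative of the degree of $I$, and $\partial_\theta$ the degree zero. The \emph{order} of a field is the least degree of a term in its Taylor series in $(I,\ep)$. The order of a bracket is at least the sum of the orders. This remains true if $\partial_{\theta_i}$ is given degree one for an angle $\theta_i$ on which none of the fields depends.

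Suppose that $\Xi$ is Hamiltonian and that $\Xi-\omega_a\cdot\partial_{\theta^a}$ has positive order. Let $\langle\Xi\rangle$ be its average over $\theta^a$, and suppose that $\Xi-\langle\Xi\rangle$ has order $k\ge1$. The field
\[
W=(\omega_a\cdot\partial_{\theta^a})^{-1}(\Xi-\langle\Xi\rangle)
\]
is Hamiltonian, uniform, and of order $k$. It is tangent to the set $I=0$, $\ep=0$, so its time-one map is uniform on a smaller neighborhood. This map pulls $\Xi$ back to $\langle\Xi\rangle$ plus terms of order $k+1$. Finitely many such steps make $\Xi$ independent of $\theta^a$, up to a negligible field. Note that a Hamiltonian field independent of $\theta^a$ has no $I^a$-component.

\paragraph{The two fast factors.}
Give $\ep$ and all the actions degree one. Averaging $X_1$ and $X_2$ separately replaces them by
\[
A_a=\nu_a(I^a)\cdot\partial_{\theta^a},\qquad\nu_a(0)=\omega_a,\quad D\nu_a(0)=T_a.
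\]
The maps used fix $\cT_1$ and $\cT_2$ pointwise, so $\bar Y$ is unchanged.

Next average $\Xi=A_1+\ep^3A_2+\ep^6Y$ over $\theta^1$. Each generator is of the form $\ep^6W'$. It preserves the form of $\Xi$ and changes $Y$ by $[W',A_1]+O(\ep)$. The third component of $[W',A_1]$ is a $\theta^1$-derivative, so $\bar Y$ is again unchanged. Thus we may assume that $Y$ is independent of $\theta^1$.

Then average $A_2+\ep^3Y$ over $\theta^2$. The generators are independent of $\theta^1$ and have no $I^1$-component, so they commute with $A_1$. They are divisible by $\ep^3$, and as before they do not change $\bar Y$. Thus we may assume that $Y$ is independent of $\theta^1$ and $\theta^2$. Its third component at $I^1=0$, $I^2=0$, $\ep=0$ is now $\bar Y$ itself.

\paragraph{The slow factor.}
Give $I^3$ degree one, give $I^1$, $I^2$ and $\ep$ degree two, and give $\partial_{\theta^1}$ and $\partial_{\theta^2}$ degree one. Since $\bar Y$ is in Kolmogorov form, $Y-\omega_3\cdot\partial_{\theta^3}$ has positive order. Average $Y$ over $\theta^3$. The generators commute with $A_1$ and $A_2$, and the terms of order one are merely replaced by their averages. The result is an integrable field in which the derivative of $\dot\theta^3$ with respect to $I^3$, at $I=0$, $\ep=0$, is $T_3$.

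\paragraph{Conclusion of the proof.}
We have conjugated $X_\ep$ to $\nu(I,\ep)\cdot\partial_\theta$ plus a negligible field, where
\[
\frac{\partial\nu}{\partial I}=
\begin{pmatrix}1&&\\&\ep^3&\\&&\ep^6\end{pmatrix}
\left[\begin{pmatrix}T_1&0&0\\0&T_2&0\\ *&*&T_3\end{pmatrix}+O(|I|+\ep)\right]
\]
and the starred blocks are bounded. The image under $\nu$ of the ball $|I|\le\ep$ therefore contains a ball of radius $\ep^7/C$, with $C$ independent of $\ep$ and of the index. By (D), some $I_*$ in the first ball has a frequency with $\gamma\ge c_d\ep^7/C$. Center the actions at $I_*$. For small $\ep$, Proposition~\ref{kol} applies with $s=\ep$ and $B=\ep^{-8}$, since the negligible field has norm $O(\ep^M)$ and $M>8\beta$. For fixed $\ep$ all the bounds obtained are independent of the index. This proves Proposition~\ref{scales}.\qed

\section{Confinement}

\subsection{Light planets}\label{light}

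We prove Theorem~\ref{planet}. Fix radii $a_1<\dots<a_n$ and a tolerance $\delta$. If the theorem fails, there is a sequence of mass vectors with $\mu\to0$ for each of which its conclusion is false, and we may assume that $r\to r^*$. This sequence is the index set, and its initial terms may be discarded. Call planet $j$ \emph{massive} if $r_j^*>0$, and a \emph{test particle} otherwise. There is at least one massive planet.

The radii may be moved slightly. So we can take them in any given open dense set, with the vector $(a_j^{-3/2})$ Diophantine. Put $\ep_j=\sqrt{a_j}$.

\paragraph{The secular field.}
Apply Proposition~\ref{nodes} with a massive planet $j_0$ as the first group and all the other planets as the second. At $(\mu,r)=(0,r^*)$ the map $\Psi$ is symplectic on the massive planets, and acts on the test particles by a rotation which depends only on the massive planets. So $D\Psi$ is injective there, and is uniformly injective along the sequence. Use Poincar\'e's variables
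\[
\lambda=\ell+g+h,\qquad L,\qquad\xi=\sqrt{L-G}\,e^{-\ii(g+h)},\qquad\zeta=\sqrt{G-Z}\,e^{-\ii h},
\]
which are analytic near circular horizontal orbits. Planet $j_0$ has no $\zeta$. The vector field is
\[
X_1+\mu Y,\qquad X_1=\sum a_j^{-3/2}L_j^{-3}\partial_{\lambda_j},
\]
with $Y$ uniform by \eqref{acc}. If $j_0$ is the only massive planet, add $\frac12\mu\eta_{j_0}c^2$ to $H$, where $\eta_{j_0}c$ is the total angular momentum. This adds to $Y$ the generator of rotations multiplied by $c$.

Let $\bar Y$ be the $(\xi,\zeta)$-component of $Y$ at $L_j=1$, averaged over the $\lambda_j$. Along the sequence it converges to a field $\bar Y_*$. The first two terms of \eqref{V0} have constant average. So in $\bar Y_*$ the massive planets follow the classical secular system, with Hamiltonian $-\sum_{j<k}r^*_jr^*_k\langle|q_j-q_k|^{-1}\rangle$. Each test particle is driven by them and acts on nothing.

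These fields commute with a common rotation of all the $\xi$ and $\zeta$, and with $\zeta\mapsto-\zeta$. So they are odd, and their linear parts are complex linear and act separately on $\xi$ and on $\zeta$. If the eigenvalues in each of these two blocks are simple, there are linear coordinates $u_a$ in which the linear part is $\dot u_a=\ii\Omega_au_a$.

A cubic monomial field has a \emph{character} $k$ under the rotations $u_a\mapsto e^{\ii\theta_a}u_a$, and is \emph{resonant} if $k\cdot\Omega=0$. By symmetry, the characters that occur satisfy $\sum|k_a|\le4$ and $\sum k_a=0$, and have an even sum over the $\zeta$-block. The terms with $k=0$ are
\[
\dot u_a=\ii\sum_b\tau_{ab}|u_b|^2u_a,
\]
and the matrix $\tau$ is the \emph{torsion}.

\begin{proposition}\label{generic}
For radii in an open dense set, $\bar Y_*$ has simple eigenvalues in each block, no resonant cubic monomial with $k\ne0$, and invertible torsion.
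\end{proposition}

\begin{proof}
We use the following theorem of Herman and F\'ejoz (F\'ejoz [2004]). Consider the secular system of $m\ge2$ planets with given positive masses. Near each point of an open dense set of radii, the $m$ frequencies of the eccentricities and the $m-1$ nonzero frequencies of the inclinations are distinct analytic functions. The only linear relation with constant coefficients among them is that their sum vanishes.

\emph{Eigenvalues.} The linear part of $\bar Y_*$ is block triangular. Its frequencies are those of the massive planets, together with the Laplace--Lagrange pair $\pm\nu_j$ of each test particle. The term added when $m=1$ shifts all frequencies by the same amount, and so affects neither simplicity nor $k\cdot\Omega$. The number $\nu_j$ depends only on $a_j$ and the massive radii. It is analytic in $a_j$, and unbounded as $a_j$ approaches an adjacent massive orbit, so it is not locally constant in $a_j$. Hence the eigenvalues are generically simple. In the coordinates $u_a$, the equations of the massive modes involve only those modes. The equations of a test particle involve only its own two modes and the massive ones.

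\emph{Resonances.} Write a nonzero character that occurs as $(k_\xi,k_\zeta,k')$, where $k_\xi,k_\zeta$ belong to one test particle and $k'$ to the massive modes. Its divisor is $\pm(k_\xi-k_\zeta)\nu_j+k'\cdot\Omega$, which is generically nonzero if $k_\xi\ne k_\zeta$. If $k_\xi=k_\zeta$, then $|k_\xi|\le1$, $k'\ne0$ and $|\sum k'_a|\le2$. For $m\ge2$ such a $k'$ is not a multiple of $(1,\dots,1)$, so the divisor is generically nonzero. For $m=1$ we must have $k_\zeta=\pm1$, which the parity condition excludes.

\emph{Torsion of a test particle.} The matrix $\tau$ is block triangular, with one diagonal block for the massive planets and a $2\times2$ block for each test particle. The latter is computed with the massive planets on horizontal circles. It is analytic in the radii, which range over a connected set once their order is fixed. So it suffices to show that it is invertible in some limit.

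If a massive planet is exterior to the particle, let the interior massive radii tend to zero, and then let the exterior ones tend to infinity in proportion. By \eqref{ring} the leading nonconstant term of the Hamiltonian is a positive multiple of $F$, and \eqref{dets} applies. If none is exterior, let all the massive radii tend to zero in proportion. The leading nonconstant term is then a nonzero multiple of
\[
2\bigl\langle(3x_3^2-|x|^2)/|x|^5\bigr\rangle=G^{-3}-3Z^2G^{-5},
\]
whose Hessian at $G=Z=1$ has determinant $-432$.

\emph{Torsion of the massive planets.} For $m=1$ the added term gives nonzero torsion, because $c=1-|\xi_{j_0}|^2$ in the limit. For $m\ge2$ the nondegeneracy is due to Chierchia and Pinzari [2011]; here is a short proof in the form needed.

The weights of the massive planets are positive. So the issue is the invertibility of the Hessian $\tau'$, with respect to the actions of the linear modes, of the $k=0$ part of the quartic terms of the Hamiltonian. This Hessian does not depend on the equivariant canonical chart, since a cubic change of variables alters only terms with $k\ne0$. Its determinant is unaffected by permutations of the modes. It is therefore a single-valued holomorphic function on the complement of the discriminant in a connected complex neighborhood of the set of radii. That complement is connected, so it suffices to find one point where $\det\tau'\ne0$.

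Use induction on $m$. Apply Proposition~\ref{nodes} with the innermost massive planet as the second group, and let its parameter $\ep$ tend to zero. Its weight $\eta$ is a fixed multiple of $\ep$. By \eqref{ham} the secular Hamiltonian is
\[
H_{\rm out}+\eta\ep^3\bigl(\langle Q\rangle+O(\ep)\bigr),
\]
and by (B) its field is that of $H_{\rm out}$ plus $\ep^3$ times a field analytic in $\ep$.

If $m=2$, then $H_{\rm out}=0$, and $\langle Q\rangle$ is a positive multiple of $c^{-3}F$, where $c$ is the variable $G$ of the outer planet. After division by $\ep^3$, the linear part at $\ep=0$ is diagonal, with simple eigenvalues in each block. So the diagonalizing map is $\mathrm{id}+O(\ep)$. Up to nonzero factors in its rows and columns, $\tau'$ tends to the second matrix in \eqref{dets}.

If $m>2$, fix the outer radii so that $H_{\rm out}$ has simple nonzero frequencies and invertible $\tau'_{\rm out}$. The diagonalizing map differs by $O(\ep^3)$ from that of $H_{\rm out}$. When the outer planets are on horizontal circles, $\langle Q\rangle=\kappa F$ with $\kappa>0$. Hence, up to positive factors in the rows and columns,
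\[
\tau'=\begin{pmatrix}\tau'_{\rm out}+O(\ep^3)&O(\ep^4)\\O(\ep^4)&\eta\ep^3\bigl(\kappa\bar F''+O(\ep)\bigr)\end{pmatrix},
\]
which is invertible for small $\ep$ by \eqref{dets}.
\end{proof}

\paragraph{The tori.}
Take the radii as in Proposition~\ref{generic}. The diagonalizing coordinates of $\bar Y$ can be chosen to converge to those of $\bar Y_*$. The eigenvectors of $\bar Y$ are orthogonal for the Hermitian form defined by the weights. So in these coordinates the symplectic form is again diagonal, with new positive weights.

Split the cubic terms of $\bar Y$ according to the pairs of characters $\pm k$. Each part is Hamiltonian. Remove the parts for which the limit of $k\cdot\Omega$ is nonzero, using the time-one map of a uniform cubic Hamiltonian field. The other parts with $k\ne0$ tend to zero along the sequence, by Proposition~\ref{generic}.

Now put $u_a=\sqrt{\alpha(1+I_a)}\,e^{\ii\theta_a}$ and divide the field by $\alpha$. It becomes
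\[
\sum_a\Bigl(\frac{\Omega_a}\alpha+\sum_b\tau_{ab}(1+I_b)\Bigr)\partial_{\theta_a}+O(\alpha)+o(1),
\]
where $o(1)$ refers to the sequence. By (D), the integrable part has a torus in $|I|<\frac14$ satisfying the hypotheses of Proposition~\ref{kol}, with $B$ independent of $\alpha$ and of the index. Fix $\alpha$ small and discard initial terms of the sequence. Then $\bar Y$ has uniform tori, as close to the origin as desired.

Apply Proposition~\ref{scales} to the family $X_1+\ep^6Y$, with no second factor. Here $\ep$ is a free parameter, and $Y$ keeps its dependence on the masses. Since $\ep_*$ is independent of the index, we may take $\ep=\mu^{1/6}$ for all late terms of the sequence. For these masses the actual system has a torus in Kolmogorov form close to the circular horizontal motions. Since $p_j-p_0=q_j+O(\mu)$, fact (P) gives the conclusion of Theorem~\ref{planet} for these masses. This contradiction proves the theorem.

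\subsection{At least one heavy planet}\label{heavy}

Fix $\mu_0>0$ and consider all masses with $\mu\ge\mu_0$. Number the planets so that $m_1\le\dots\le m_n$. Then $r_n=1$. Put $\ep_n=1$, so that $\eta_n\ge\frac12$.

Call a state \emph{$b$-circular} if $|L_j-1|$, the eccentricity and the inclination are less than $b$ for each planet. We shall always take $\ep_j\le\ep_{j+1}/4$. In a $\frac1{10}$-circular state we then have $0.72<|x_j|<1.34$, and
\begin{equation}\label{sep}
\sum_{j<k}|q_j|\le0.13\,|q_k|.
\end{equation}
In particular each $\rho_{jk}$ is comparable to $q_k$, and makes an angle of less than $30^\circ$ with the horizontal plane. The aim is to find $\frac1{10}$-circular tori in Kolmogorov form, with the $\ep_j$ independent of the masses. There are two cases.

\paragraph{The other planets are all light.}
Choose $b_1,\dots,b_{n-1}>0$ with $b_j\le b_{j+1}/4$ and with $(b_j^{-3})$ Diophantine. Put $\ep_j=b_j\ep$. Consider first the model in which the interaction in $H$ is replaced by
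\[
\mu\sum_{j<n}w_jV(q_n,q_j,\sigma_j).
\]
It is rotation invariant, and (B) holds for it with $Q_j=V_2(q_n,x_j)$. Apply Proposition~\ref{nodes} with planet $n$ as the first group. Since $S/G=O(\ep)$, the map $\Psi$ is uniform in $\ep$ and is the identity at $\ep=0$. Let $g_n$ be the longitude of the pericenter of planet $n$, and make the canonical change
\begin{equation}\label{cyc}
c=G_n+\sum_{j<n}\frac{\eta_j}{\eta_n}Z_j,\qquad h_j'=h_j-g_n.
\end{equation}
Then $\eta_nc$ is the total angular momentum, and $g_n$ is cyclic. Add $\frac12\eta_nc^2$ to the Hamiltonian. After multiplication by $\ep^3$, the field has the form \eqref{three} with
\[
X_1=\sum_{j<n}b_j^{-3}L_j^{-3}\partial_{\ell_j},\qquad X_2=L_n^{-3}\partial_{\ell_n}+c\,\partial_{g_n}.
\]
The third factor consists of the variables $(g_j,G_j,h_j',Z_j)$, $j<n$. Take $\cT_1$ and $\cT_2$ at $L_j=1$ and $c=c_0$, where $c_0<1$ is close to $1$ and $(1,c_0)$ is Diophantine. By \eqref{ring}, $\bar Y$ is the direct sum of the fields of the Hamiltonians $\mu b_j^3F/(4M_nc_0^3)$. It has uniform tori by Proposition~\ref{kozai} and (D). By Proposition~\ref{scales} we can fix $\ep$ so that the model has uniform tori, and they can be taken $\frac1{20}$-circular.

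With $\ep$ fixed, \eqref{acc} shows that the true field, with the same added term, differs from that of the model by a Hamiltonian field of size $O(r_{n-1})$. By Proposition~\ref{kol} there is $r_0>0$ such that the required tori exist whenever $r_{n-1}\le r_0$.

\paragraph{Two heavy planets: the outer pair.}
Suppose from now on that $r_{n-1}\ge r_0$. Let $H_j$ consist of the terms of \eqref{ham} with index at least $j$, and let $\Sigma_j$ be the set $\Sigma$ of the planets $j,\dots,n$. We prove the following by descending induction on $j\le n-1$.
\begin{quote}
($*_j$) There are $\ep_j,\dots,\ep_{n-1}$, independent of the masses, for which $H_j$ has uniform tori in $\Sigma_j$ that are $\frac1{10+j}$-circular.
\end{quote}

For $j=n-1$, write $\ep=\ep_{n-1}$ and $\eta=\eta_{n-1}$. Apply Proposition~\ref{nodes} and the change \eqref{cyc} to the two outer planets, but add nothing to the Hamiltonian. We have $\eta/\eta_n=\ep\Lambda$, where $\Lambda$ lies between two positive constants because $r_{n-1}\ge r_0$.

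The pericenter of planet $n$ moves more slowly than the elements of planet $n-1$, by a factor $\ep$. So put $g_n=\ep\varphi$, taking $1/\ep$ to be an integer. Since $g_n$ is cyclic, the field descends to the finite quotient in which $\varphi$ is taken modulo $2\pi$. The pair $(\varphi,c)$ has the weight $\ep\eta_n=\eta/\Lambda$.

After multiplication by $\ep^3$, the field has the form \eqref{three} with
\[
X_1=L_{n-1}^{-3}\partial_{\ell_{n-1}},\qquad X_2=L_n^{-3}\partial_{\ell_n},
\]
and with the third factor $(g,G,h',Z,\varphi,c)$. The Hamiltonian of $Y_\ep$ is $\mu\eta(Q_{n-1}+O(\ep))$, where the function in parentheses is uniform in $\ep$. The ratios of $\eta$ to the weights are $1$, $\ep\Lambda$ and $\Lambda$, so $Y_\ep$ is uniform. By \eqref{ring}, $\bar Y$ is the field of $\mu c^{-3}F/(4M_n)$ with the weights $1,1,1/\Lambda$. It has uniform tori, as nearly circular as desired, by Proposition~\ref{kozai} and (D).

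Fix $\ep$ by Proposition~\ref{scales}, and lift the resulting tori from the quotient. This multiplies one angle, one frequency and one row of the twist by the fixed rational number $\ep$, and divides one weight by it. The tori therefore remain uniform, which proves ($*_{n-1}$).

\paragraph{Two heavy planets: the remaining planets.}
Assume ($*_{j+1}$), and write $\ep=\ep_j$. Apply Proposition~\ref{nodes} with the planets $j+1,\dots,n$ as the first group and planet $j$ as the second. The angular momentum of the first group is bounded below, so $S/G=O(\ep)$. Thus $\Psi$ is uniform in $\ep$, and is the identity at $\ep=0$.

The Hamiltonian $H_{j+1}$ and the Kepler term of planet $j$ are unchanged by $\Psi$. By (B), the field of $H_j$, multiplied by $\ep^3$, has the form \eqref{three}. Here $X_1=L_j^{-3}\partial_{\ell_j}$, the field $X_2$ is that of $H_{j+1}$, and the third factor is $(g_j,G_j,h_j,Z_j)$. The torus $\cT_2$ is supplied by ($*_{j+1}$), and $\bar Y$ is the field of the average of $\mu Q_j$.

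The angular momentum is a first integral of $X_2$, so it is constant on $\cT_2$. Its Hamiltonian field, which generates the rotations about $e_3$, is therefore tangent to $\cT_2$. It commutes with a minimal linear flow there, and so is constant in the angles. Consequently the average of $Q_j$ over $\cT_2$ is an axially symmetric quadratic form in $x=x_j$. That form is harmonic, because $V_2$ is. So it equals $\kappa(3x_3^2-|x|^2)$, where
\[
\kappa=\sum_{k>j}r_k\Bigl\langle\frac{|\rho_{jk}|^2-3(\rho_{jk}\cdot e_3)^2}{4|\rho_{jk}|^5}\Bigr\rangle.
\]
By \eqref{sep} each average is positive, and is bounded above and below independently of the masses. Since $r_n=1$, the same is true of $\kappa$.

Thus $\bar Y$ is the field of $\mu\kappa F$, which has uniform tori, as nearly circular as desired, by Proposition~\ref{kozai} and (D). Proposition~\ref{scales} gives ($*_j$) for small $\ep$. No lower bound on $r_j$ has been used. The induction ends with ($*_1$), which provides the required tori.

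\subsection{All masses}

Apply Theorem~\ref{planet} with $a_j=j$ and $\delta=\frac14$, and let $\mu_0$ be the resulting threshold. For $\mu\le\mu_0$ there is a set of positive measure of quasi-periodic motions with all distances between $\frac12$ and $2n+1$.

For $\mu\ge\mu_0$, Section~\ref{heavy} and fact (P) give a set of positive measure of $\frac1{10}$-circular quasi-periodic motions. The numbers $\ep_j$ are given by one of two lists, which depend only on $N$. For $i<k$, the vector $p_k-p_i$ is $q_k$ plus a combination of $q_1,\dots,q_{k-1}$ with coefficients at most one in absolute value. By \eqref{sep} all the distances lie between two positive constants depending only on $N$.

In each case a rescaling of lengths brings the lower bound to $1$. This proves Theorem~\ref{main}.

\section*{Summary}

Two theorems about the spatial problem \eqref{newton} have been established.

\begin{theorem}\label{main}
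For every $N\ge3$ there is a constant $K$ with the following property. For all positive masses $m_0,\dots,m_{N-1}$, there is a set of initial conditions of positive measure for which the motion is quasi-periodic and
\[
1\le|p_j(t)-p_k(t)|\le K\qquad\text{for all $j\ne k$ and all $t\in\R$.}
\]
\end{theorem}

\begin{theorem}\label{planet}
Given $n\ge2$, radii $0<a_1<\dots<a_n$, and $\delta>0$, there is $\mu_0>0$ with the following property. Let $m_0=1$, and let $m_1,\dots,m_n$ be any numbers in $(0,\mu_0]$. Then there is a set of initial conditions of positive measure for which the motion is quasi-periodic, and each $p_j-p_0$ stays for all time within $\delta$ of the circle of radius $a_j$ about the origin in the plane orthogonal to the angular momentum.
\end{theorem}

The constant $K$ depends on $N$ alone, but the proof gives no numerical value for it, and the heavy bodies in the motions constructed are widely spaced. The tori do not separate the energy surfaces, so what is confined is a set of positive measure, and nothing is asserted about open sets.

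\section*{References}
\begingroup\footnotesize\parindent0pt\parskip2pt

Arnold, V. I. [1963]. Small denominators and problems of stability of motion in classical and celestial mechanics. \emph{Russian Math. Surveys} 18(6), 85--191.

Arnold, V. I. [2004]. \emph{Arnold's Problems}. Springer and PHASIS.

Chierchia, L. and G. Pinzari [2011]. The planetary $N$-body problem: symplectic foliation, reductions and invariant tori. \emph{Invent. Math.} 186, 1--77.

Deprit, A. [1983]. Elimination of the nodes in problems of $n$ bodies. \emph{Celestial Mech.} 30, 181--195.

Dolgopyat, D., B. Fayad and J. Paradela [2026]. Kolmogorov invariant torus theorem for weakly interacting particles I: Full dimensional tori. arXiv:2605.15928.

Eliasson, L. H., B. Fayad and R. Krikorian [2015]. Around the stability of KAM tori. \emph{Duke Math. J.} 164, 1733--1775.

F\'ejoz, J. [2002]. Quasiperiodic motions in the planar three-body problem. \emph{J. Differential Equations} 183, 303--341.

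F\'ejoz, J. [2004]. D\'emonstration du `th\'eor\`eme d'Arnold' sur la stabilit\'e du syst\`eme plan\'etaire (d'apr\`es Herman). \emph{Ergodic Theory Dynam. Systems} 24, 1521--1582.

Han, Y., Y. Li and Y. Yi [2010]. Invariant tori in Hamiltonian systems with high order proper degeneracy. \emph{Ann. Henri Poincar\'e} 10, 1419--1436.

Jefferys, W. H. and J. Moser [1966]. Quasi-periodic solutions for the three-body problem. \emph{Astron. J.} 71, 568--578.

Kolmogorov, A. N. [1954]. On conservation of conditionally periodic motions for a small change in Hamilton's function. \emph{Dokl. Akad. Nauk SSSR} 98, 527--530.

Kozai, Y. [1962]. Secular perturbations of asteroids with high inclination and eccentricity. \emph{Astron. J.} 67, 591--598.

Lidov, M. L. [1962]. The evolution of orbits of artificial satellites of planets under the action of gravitational perturbations of external bodies. \emph{Planet. Space Sci.} 9, 719--759.

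Lieberman, B. B. [1971]. Existence of quasi-periodic solutions to the three-body problem. \emph{Celestial Mech.} 3, 408--426.

Moser, J. [1967]. Convergent series expansions for quasi-periodic motions. \emph{Math. Ann.} 169, 136--176.

Patrick, G. W. [2002]. Stability by KAM confinement of certain wild, nongeneric relative equilibria of underwater vehicles with coincident centers of mass and buoyancy. arXiv:math/0204028.

Pinzari, G. [2018]. Perihelia reduction and global Kolmogorov tori in the planetary problem. \emph{Mem. Amer. Math. Soc.} 255, no.~1218.

P\"oschel, J. [1982]. Integrability of Hamiltonian systems on Cantor sets. \emph{Comm. Pure Appl. Math.} 35, 653--696.

Robutel, P. [1995]. Stability of the planetary three-body problem II. KAM theory and existence of quasiperiodic motions. \emph{Celestial Mech. Dynam. Astronom.} 62, 219--261.

Zhao, L. [2014]. Quasi-periodic solutions of the spatial lunar three-body problem. \emph{Celestial Mech. Dynam. Astronom.} 119, 91--118.

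\endgroup
\end{document}
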